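# Deterministic Dynamic Matching in Doubly Logarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A constant-factor approximate maximum matching can be maintained in a fully dynamic graph in constant time per update, provided that the algorithm may toss coins. Deterministically, constant time is known only for *fractional* matchings. For integral matchings, all known deterministic bounds are at least logarithmic in the number $n$ of vertices.

We give a deterministic algorithm that maintains a $(2+\epsilon)$-approximate maximum matching in general graphs. Its amortized update time is $\epsilon^{-O(1)}\log\log n$, and it makes $O(1/\epsilon)$ changes to the matching per update in the worst case. It rests on a deterministic procedure that rounds a dynamic fractional matching in $\epsilon^{-O(1)}\log\log n$ *worst-case* time per change. For fixed $\epsilon$, both time bounds improve exponentially on the previous deterministic ones.

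We follow the principle of Solomon and Solomon that an outdated solution can stay in service while it is gradually exchanged for a new one, and we apply it to the color classes of an edge coloring. To supply the classes, we split an $m$-edge graph into $R$ balanced parts deterministically in $O(m\log\log R)$ time, leaving out a small constant fraction of the edges. We do not reach constant update time.

## 1 Introduction

A fully dynamic matching algorithm receives edge insertions and deletions in an initially empty $n$-vertex graph $G$, and must hold a large matching at all times. Let $\mu(G)$ be the maximum matching size, and call a matching a *$\beta$-MCM* if it has at least $\mu(G)/\beta$ edges. The main cost of such an algorithm is its *update time*. A second cost is its *recourse*, the number of edges that enter or leave the matching after an update.

With randomization, a 2-MCM can be maintained in constant amortized time [Sol16], improving on the logarithmic time of [BGS11]. These algorithms assume that the updates are chosen without knowledge of the matching. That assumption fails when the matching influences later updates, as it often does when the algorithm is a subroutine. Deterministic algorithms need no such assumption, and they have been studied extensively [BHN16, BKi21, Kis22, BKSW24].

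The deterministic state of the art has a conspicuous gap. A $(2+\epsilon)$-approximate fractional matching can be maintained in $O(1/\epsilon^2)$ amortized time [BK19]; see also [BCH17]. But the fastest known way to turn it into a matching takes $\tilde O(\log n)$ time for fixed $\epsilon$ [BKSW24]. To our knowledge, the following question was open for every constant approximation ratio.

> **Question 1.** Can a deterministic algorithm maintain an $O(1)$-MCM in $o(\log n)$ time per update?

We answer it affirmatively, with ratio $2+\epsilon$ and time $O(\log\log n)$ for every fixed $\epsilon>0$.

**1.1 Gradual transformations.** One update changes $\mu(G)$ by at most one. A good matching therefore remains good for about $\epsilon\mu(G)$ updates, as Gupta and Peng observed [GP13]. Solomon and Solomon showed that this window is also long enough to *exchange* the matching for another one, a few edges at a time, without passing through a much smaller matching. They obtained the following reduction, which is deterministic.

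**Fact 1.1** ([SS21]). *Suppose that an algorithm maintains a $\beta$-MCM with amortized update time $T$, and can list it in time linear in its size. Then a $\beta(1+\epsilon)$-MCM can be maintained with amortized update time $T+O(1/\epsilon)$ and worst-case recourse $O(1/\epsilon)$.*

From this viewpoint a dynamic algorithm needs two things: a supply of replacement solutions, and a way to phase each one in. In [SS21] the supply comes from a given algorithm, and the goal is low recourse. Our goal is low update time, so we must produce the supply ourselves. The objects that we phase in and out are sparse subgraphs. Every intermediate state must give each vertex no more than roughly its fair share of edges.

**1.2 Our contribution.** We work on the word RAM with $\Theta(\log n)$-bit words and polynomial space. An edge *coloring* need not be proper. Our first result provides the supply.

> **Theorem 1.2 (Splitting).** There is a constant $c$ for which the following holds. Given a multigraph with $m$ edges, $R=2^\ell\ge2$ and $\epsilon>0$, one can deterministically color all but $\epsilon m$ edges with $R$ colors, so that every vertex $v$ has at most
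> $$(1+\epsilon)\deg(v)/R+(2\ell)^c$$
> edges of each color. The running time is $O(m(\log\ell+1/\epsilon))$.

The classical method, repeated halving along Euler tours, takes $\Theta(m\ell)$ time.

For a fractional matching $x$, write $x(v)=\sum_{e\ni v}x_e$ and $\|x\|=\sum_e x_e$. Following [ACCSW18, Waj20], call $x$ *$\epsilon$-approximately maximal* if every edge $e$ of $G$ satisfies one of two conditions:

- $x_e>\epsilon$; or
- some endpoint $v$ of $e$ has $x(v)\ge1-\epsilon$, and all edges at $v$ have value at most $\epsilon$.

A *change* to $x$ resets one coordinate.

> **Theorem 1.3 (Rounding).** Let $x$ be a fractional matching of $G$ that starts at zero and undergoes changes. A matching $M$ in the support of $x$ can be maintained deterministically, in worst-case time $\epsilon^{-O(1)}\log\log n$ per change, with these guarantees.
>
> 1. If $G$ is bipartite, then $|M|\ge(1-O(\epsilon))\|x\|$.
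> 2. In any graph, whenever $x$ is $\epsilon$-approximately maximal, $|M|\ge(1/2-O(\epsilon))\mu(G)$.

For fixed $\epsilon$, the best previous deterministic rounding takes $\tilde O(\log n)$ amortized time. The best previous *randomized* rounding that succeeds with high probability against an adaptive adversary takes $\tilde O((\log\log n)^2)$ time. Both are due to Bhattacharya, Kiss, Sidford and Wajc [BKSW24]. Theorem 1.3 improves on both in its dependence on $n$. Its dependence on $\epsilon$ is worse than theirs.

**1.2.1 Application: deterministic dynamic matching.** We use the following known algorithm.

**Fact 1.4** ([BK19]; for this formulation see [Waj20]). *An $\epsilon$-approximately maximal fractional matching can be maintained explicitly and deterministically in $O(1/\epsilon^2)$ amortized time per edge update. In particular, it undergoes $O(1/\epsilon^2)$ changes per update, amortized.*

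Rounding its output answers Question 1.

> **Theorem 1.5.** A $(2+\epsilon)$-MCM of a fully dynamic general graph can be maintained deterministically with amortized update time $\epsilon^{-O(1)}\log\log n$ and worst-case recourse $O(1/\epsilon)$.

The time bound is amortized only because the one in Fact 1.4 is.

**1.3 Related work.** Several of our ingredients come from earlier work.

- Wajc [Waj20] rounds a fractional matching by grouping edges of similar value, coloring each group, and keeping a few random colors. This gives constant expected amortized time against an adversary who sees only the output.
- Raising the smallest nonzero value in stages, with a small additive error at each vertex, is from [BKSW24].
- Background rebuilding is common in worst-case algorithms, for example [CS18, Kis22].
- Labeling an edge by a pair of numbers, one from each endpoint, is Kuhn's defective edge coloring [Kuh09].
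- Applying an extractor to such a pair, and then choosing a short seed jointly, is an idea from protocols for random selection [GVZ06]; see also [SV05].
- Smoothing a nearly uniform distribution by one expander step goes back to Goldreich and Wigderson [GW97].

Our contribution is to combine the last three tools into a fast deterministic splitting algorithm, and to deploy it with worst-case guarantees.

**1.4 Organization.** Section 2 reviews the halving scheme and explains where it loses a logarithm. Section 3 proves the theorems, first in the static setting and then in the dynamic one. Section 4 shows what constant update time would require. Appendix A lists open problems.

We assume that $1/\epsilon$ is a power of two between a large constant and $n$, and that all multigraphs are loopless and of size polynomial in $n$. Hidden constants are absolute. Arrays are initialized lazily, in constant time.

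## 2 The halving scheme

**2.1 Halving.** To *refine* a coloring, we run a coloring procedure on the disjoint union of its color classes, treating each pair (vertex, color) as a separate vertex. Forming this union takes linear time, by renaming vertices and radix sorting. The following lemma is classical [Gab76].

**Lemma 2.1.** *In $O(mt)$ time, the edges of a multigraph can be colored with $2^t$ colors so that a vertex of degree $d$ has at most $d/2^t+2$ edges of each color.*

*Proof.* Join a new vertex to all vertices of odd degree. Take an Euler tour of each component, starting at the new vertex if the component contains it, and color its edges alternately. A vertex of degree $d$ gets at most $d/2+1$ edges of each color. Refine in this way $t$ times in all. ∎

**2.2 Update time.** Suppose that $G$ is $D$-regular. Split it into $\epsilon D$ classes of degree about $1/\epsilon$. Each class is sparse and contains an almost perfect matching. We can use one class until too many of its edges are deleted, and then move to another.

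An adversary who deletes exactly the matched edges forces us to use up class after class. So the time per update is essentially the time per edge spent on splitting. A random split costs $O(1)$ per edge. Lemma 2.1 costs $\Theta(\log D)$, since each pass determines one bit of the color. We will determine a constant fraction of the *remaining* bits in each pass.

## 3 Proofs of Theorems 1.2, 1.3 and 1.5

**3.1 Splitting a static graph.** Throughout this subsection, $R=2^\ell$, where $\ell\ge2$ and $\ell=O(\log n)$. We first split coarsely, losing a constant factor in each of $O(\log\ell)$ passes. A final pass removes the accumulated loss.

We start with polylogarithmically many colors.

**Lemma 3.1.** *Let $S\le(\log n)^{O(1)}$ be a power of two. In $O(m)$ time, the edges of a multigraph can be colored with $S$ colors so that a vertex of degree $d$ has at most $C_1(d/S+1)$ edges of each color. The constant $C_1$ depends only on the exponent in the bound on $S$.*

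*Proof.* Suppose first that $S\ge2$ is at most the word size. Divide the edges at each vertex into $\lceil 2d/S\rceil$ groups of at most $S/2$ edges. For each group, store in one word the set of colors used in it. An edge lies in two groups, which forbid at most $S-2$ colors, so a free color can be found in constant time. Color the edges greedily. A vertex then has at most $2d/S+1$ edges of each color.

A general $S\ge2$ is a product of $i=O(1)$ such powers of two. Refining $i$ times gives the bound $2^id/S+i$. ∎

A function $\mathrm{Ext}:\{0,1\}^p\times[S]\to\{0,1\}^j$ is a *$(\kappa,\eta)$-extractor* if it has the following property. Whenever $X$ takes each value with probability at most $2^{-\kappa}$, and $U$ is independent and uniform on $[S]$, the output $\mathrm{Ext}(X,U)$ is within total variation distance $\eta$ of uniform.

**Fact 3.2** ([GUV09]). *For all integers $p\ge 2j\ge2$ and all $\eta\in(0,1/2)$, there is a $(2j,\eta)$-extractor $\{0,1\}^p\times[S]\to\{0,1\}^j$ in which $S\le(p/\eta)^{O(1)}$ is a power of two. It can be evaluated deterministically in time $(p/\eta)^{O(1)}$.*

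Think of the two endpoints of an edge as two parties who must select a random color together. Each vertex numbers its edges cyclically, and this numbering serves as its coin. The number supplied by the other endpoint is arbitrary. The pair of numbers is thus a weak random source for both endpoints. An extractor purifies it using a seed so short that Lemma 3.1 can choose it.

**Lemma 3.3 (Coarse splitting).** *There are integer constants $a,C\ge2$ for which the following holds. Let $1\le j\le\ell$, $K=2^j$ and $\Delta\ge(K\ell)^a$. Given a multigraph of maximum degree at most $\Delta$, one can color all but $O(m/\ell^2)$ edges with $K$ colors so that each class has maximum degree at most $C\Delta/K$. The running time is $O(m+(K\ell)^a)$.*

*Proof.* Put $W=4K^2$ and $\eta=1/\ell^2$. Take the extractor of Fact 3.2 with $p=4j+4$, and identify its domain with $[W]^2\times[S]$. Here $S=\ell^{O(1)}$. Choose $a$ so that $KW^2S/\eta\le(K\ell)^a$ and the extractor can be tabulated in $O((K\ell)^a)$ time.

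*Labels.* Every vertex numbers its edges cyclically with numbers from $[W]$. The *label* $\xi(e)\in[W]^2$ of an edge $e=uv$ with $u<v$ is the pair of its numbers at $u$ and at $v$. Let $n_v(\xi)$ be the number of edges at $v$ with label $\xi$. One of the two entries of such a label was supplied by $v$. Hence, if $v$ has degree $d\ge W$,
$$n_v(\xi)\le2\lceil d/W\rceil\le d/K^2. \tag{1}$$

*Seeds.* Form the multigraph in which $e=uv$ joins $(u,\xi(e))$ to $(v,\xi(e))$. Apply Lemma 3.1 to it, and call the resulting color of $e$ its *seed* $s(e)\in[S]$. At most $C_1(n_v(\xi)/S+1)$ edges at $v$ have a given label $\xi$ and a given seed.

*Colors.* Give $e$ the color $\mathrm{Ext}(\xi(e),s(e))$.

A vertex of degree less than $W^2S/\eta\le\Delta/K$ needs no further attention. Consider a vertex $v$ of degree $d\ge W^2S/\eta$. Let $T$ be the set of colors that occur more than $2C_1d/K$ times at $v$, and let $N_T$ be the number of edges at $v$ whose color is in $T$. By (1), the label $X$ of a uniformly random edge at $v$ takes each value with probability at most $2^{-2j}$. Therefore
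$$
\begin{aligned}
N_T&\le\sum_{(\xi,s):\,\mathrm{Ext}(\xi,s)\in T}C_1\Big(\frac{n_v(\xi)}S+1\Big)\\
&\le C_1d\,\Pr[\mathrm{Ext}(X,U)\in T]+C_1W^2S\\
&\le C_1d\,|T|/K+2C_1\eta d .
\end{aligned}
$$
By the definition of $T$, the first term in the last line is at most $N_T/2$. So $N_T\le4C_1\eta d$.

Uncolor these edges at every such vertex. At most $8C_1\eta m$ edges are lost, and every class now has maximum degree at most $2C_1\Delta/K$. Each step takes linear time once the table is built. ∎

The next lemma removes an imbalance $\Gamma$ in $O(\log(\ell\Gamma))$ passes.

**Lemma 3.4 (Balancing).** *Let $\Gamma\ge1$, let $h\ge\ell^2\sqrt\Gamma$ be a power of two, and let $P\ge\ell(2h^2+1)$. Suppose that a multigraph of maximum degree at most $RP$ is colored with $R$ colors, and that each class has maximum degree at most $\Gamma P$. One can recolor all but $2m/\ell$ edges with $R$ colors so that each class has maximum degree at most $(1+2/\ell)P$. The running time is $O((m+R)\log h)+h^{O(1)}$.*

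*Proof.* Identify the colors with $\mathbb F_2^\ell$. We use the small-bias set of [AGHP92]. For $s=(\alpha,\beta)\in\mathbb F_h^2$, let $z_s\in\mathbb F_2^\ell$ have coordinates $\langle\alpha^i,\beta\rangle$ for $0\le i<\ell$. The inner product here is that of binary representations.

For nonzero $\gamma\in\mathbb F_2^\ell$, we have $\gamma\cdot z_s=\langle p_\gamma(\alpha),\beta\rangle$, where $p_\gamma$ is a nonzero polynomial of degree less than $\ell$. Thus
$$0\le\mathbb E_s\,(-1)^{\gamma\cdot z_s}=\Pr_\alpha[p_\gamma(\alpha)=0]\le\ell/h. \tag{2}$$
Tabulate the vectors $z_s$ in $h^{O(1)}$ time.

Use Lemma 2.1 to split each class into $h^2$ subclasses, indexed by $s$. An edge of color $\chi$ in subclass $s$ receives the new color $\chi+z_s$.

Fix a vertex of degree $d\le RP$. Let $f(\chi)$ and $f'(\chi)$ count its edges of color $\chi$ before and after recoloring, and put $g(\chi)=\mathbb E_s f(\chi+z_s)$. Then
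$$f'(\chi)\le\sum_s\big(f(\chi+z_s)/h^2+2\big)=g(\chi)+2h^2 .$$
By (2), passing from $f$ to $g$ multiplies each nonconstant Fourier coefficient by a number in $[0,\ell/h]$. Parseval's identity gives
$$\sum_\chi\big(g(\chi)-d/R\big)^2\le\frac{\ell^2}{h^2}\sum_\chi f(\chi)^2\le\frac{\ell^2}{h^2}\,\Gamma Pd\le\frac{Pd}{\ell^2}. \tag{3}$$

At this vertex, keep at most $\lceil P+P/\ell\rceil+2h^2\le(1+2/\ell)P$ edges of each color, and uncolor the rest. If any edge of color $\chi$ is lost, then $\tau=g(\chi)-d/R$ exceeds $P/\ell$. The number lost is then at most $\tau\le\tau^2\ell/P$. By (3), the vertex loses at most $d/\ell$ edges in all. Summing over the vertices proves the lemma. ∎

*Proof of Theorem 1.2.* If $\ell\le C_0/\epsilon$, where $C_0$ is a large constant, use Lemma 2.1. Otherwise, let $P$ be a power of two in $[\ell^b,2\ell^b)$, for a large constant $b$ fixed below.

If $m\le RP$, distribute the edges among the colors cyclically. Each class then has at most $P$ edges, and we are done. So assume $m>RP$. Replace each vertex $v$ by $\lceil\deg(v)/(RP)\rceil$ copies, each of degree at most $RP$.

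We now refine the trivial coloring in rounds. After $i$ rounds there are $2^{\ell-r}$ colors, for some $r$, and every class has maximum degree at most $C^i2^rP$. Initially $i=0$ and $r=\ell$.

While $r>0$, refine using Lemma 3.3 with $j=\lceil r/a\rceil$, and replace $r$ by $r-j$. Provided that $P\ge(2\ell)^a$, we have
$$(2^j\ell)^a\le2^r(2\ell)^a\le2^rP\le m .$$
So the lemma applies, it preserves the invariant, and the round takes $O(m)$ time.

Each round multiplies $r$ by at most $1-1/a$, so there are $O(\log\ell)$ rounds. They lose $O(m/\ell)$ edges in total. At the end there are $R$ classes of maximum degree at most $\Gamma P$, where $\Gamma=C^{O(\log\ell)}=\ell^{O(1)}$ does not depend on $b$.

Let $h=\ell^{O(1)}$ be the least power of two allowed in Lemma 3.4. Fix $b$ so that $P$ is at least $(2\ell)^a$, at least $\ell(2h^2+1)$, and at least the $h^{O(1)}$ term in that lemma's running time. Apply Lemma 3.4 to the colored edges. This takes $O(m\log\ell)$ time.

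Finally, merge the copies of each vertex. The number of edges of one color at $v$ is at most
$$(1+2/\ell)P\,\Big\lceil\frac{\deg(v)}{RP}\Big\rceil\le(1+\epsilon)\frac{\deg(v)}R+2P .$$
The number of uncolored edges is $O(m/\ell)$, which is at most $\epsilon m$ by the choice of $C_0$. ∎

**3.2 The fully dynamic setting.** We next maintain a $1/R$ fraction of a dynamic multigraph, spread fairly over its vertices. One color class is such a fraction, but switching to another class at once would be too slow.

We therefore keep $k=1/\epsilon$ *slots*, each holding part of a class, and regard their average as the output. The slots are replaced one at a time, and each is replaced edge by edge. Only one slot is ever in transit, so the average stays accurate throughout. This is our counterpart of the gradual transformation of [SS21].

**Lemma 3.5.** *Let $R=2^\ell\ge2$, and let $F$ be an initially empty dynamic multigraph. One can deterministically maintain $k$ subsets of its current edges, called slots. Each update takes worst-case time $O(\epsilon^{-2}+\epsilon^{-1}\log\ell)$ and causes $O(\epsilon^{-2})$ changes to the slots. After every update, with $m=|F|$:*

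*(a) Every slot has at most $(1+O(\epsilon))m/R+O(1)$ edges. All slots but at most one have at least $(1-O(\epsilon))m/R-O(1)$ edges.*

*(b) Every slot $A$ satisfies $\sum_v\big(\deg_A(v)-\deg_F(v)/R-(2\ell)^c\big)^+=O(\epsilon m/R+1)$.*

*Proof.* Divide the updates into windows. If window $t$ starts with $m_t$ edges, it lasts $\lambda_t=\lfloor\epsilon m_t\rfloor+1$ updates. Any three consecutive windows contain $O(\epsilon m+1)$ updates, where $m$ is the size of $F$ at any moment in them. Put
$$q_t=\max\Big\{0,\Big\lfloor\frac{(1-4\epsilon)m_t-3}R\Big\rfloor\Big\}.$$

*Building a supply.* If $q_t>0$, we do the following in the background during window $t$.

1. Copy the edges that were present at the start of the window, skipping those deleted before they are reached. Call the copy $F_t$.
2. Apply Theorem 1.2 to $F_t$.
3. Put each colored edge that is still present into a doubly linked list for its color. Keep the length of each list, and a list of the *rich* colors, namely those with at least $q_t$ edges.

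Deletions are applied to these structures through pointers, in constant time. Since $R\le m_t$, the total work is $O(m_t(\log\ell+1/\epsilon))$. Spread evenly over the window, it fits the claimed time bound.

At most $\epsilon m_t$ edges are left uncolored. Also, $\lambda_t+\lambda_{t+1}\le3\epsilon m_t+3$. So throughout window $t+1$ the lists hold at least $(1-4\epsilon)m_t-3\ge Rq_t$ edges, and a rich color always exists.

*Phasing it in.* To *refresh* a slot during window $t+1$, first empty it edge by edge. Then choose a rich color, and copy edges from its list until $q_t$ have been copied or the list ends. Different slots may use the same color. An edge deleted from $F$ is removed from all slots at once, in $O(k)$ time.

If $q_t>0$, window $t+1$ consists of $R$ rounds, and each round refreshes the $k$ slots in order. A refresh takes $O(q_{t-1}+q_t)=O(m_t/R)$ steps. Pad all refreshes to the same length, and spread the $O(km_t)$ steps evenly over the $\lambda_{t+1}=\Omega(\epsilon m_t)$ updates. This costs $O(\epsilon^{-2})$ steps per update. Each round spans at most $\lambda_{t+1}/R+2$ updates.

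If $q_t=0$, then $m_t=O(R)$ and $q_{t-1}=O(1)$. In this case we empty all slots at the first update of window $t+1$, in $O(k)$ time.

*Proof of (a).* Consider a moment in window $t+1$. Both $q_{t-1}$ and $q_t$ equal $m/R\pm O(\epsilon m/R+1)$, which gives the upper bound. If either of them is zero, then $m/R=O(1)$ and the lower bound is trivial.

Otherwise, every slot not in transit began its latest refresh within the last two rounds. Only $O(\epsilon m/R+1)$ updates have occurred since then. Its color was rich when it was chosen, and each later update has cost the slot at most one edge. This gives the lower bound.

*Proof of (b).* A nonempty slot $A$ is contained in one color class of some $F'\in\{F_{t-1},F_t\}$. Thus $\deg_A(v)\le(1+\epsilon)\deg_{F'}(v)/R+(2\ell)^c$. The sum in (b) is therefore at most
$$\frac{2\epsilon|F'|+2|F'\setminus F|}R=O\Big(\frac{\epsilon m+1}R\Big).\qquad ∎$$

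We apply Lemma 3.5 to each scale of a fractional matching separately. An *$L$-level vector* is a multigraph in which each edge has weight $2^{-i}$ for an integer *level* $i\in[0,L]$. An update inserts or deletes one edge. We keep the notation $x(v)$ and $\|x\|$, but we do not require $x(v)\le1$.

**Lemma 3.6 (Level reduction).** *Let $x$ be an initially empty dynamic $L$-level vector, with $2\le L=O(\log n)$. One can deterministically maintain an $L'$-level vector $y$, with $L'=O(\log(L/\epsilon))$. Each update takes worst-case time $O(\epsilon^{-2}+\epsilon^{-1}\log L)$ and causes $O(\epsilon^{-2})$ updates to $y$. The following hold.*

*(a) The edges of $y$ are copies of current edges of $x$. Each edge of $x$ either appears once with its own weight, or has at most $k$ copies of total weight at most $\epsilon^4$.*

*(b) $\big|\|y\|-\|x\|\big|=O(\epsilon)(\|x\|+1)$.*

*(c) $\sum_v(y(v)-x(v)-\epsilon)^+=O(\epsilon)(\|x\|+1)$.*

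*Proof.* Let $B=(2L)^c$, and let $j$ be the least integer with $2^j\ge LB/\epsilon^4$. Edges of level at most $j$ pass to $y$ unchanged. For each level $i>j$, run Lemma 3.5 on the edges of that level, with $R=2^{i-j}$. For each occurrence of an edge in a slot, put into $y$ a copy of weight $2^{-j}/k$.

This gives (a), with $L'=j+\log_2k$. An update affects only one level, so the time bound and the bound on updates to $y$ follow from Lemma 3.5.

Let $x_i$ be level $i>j$ of $x$, let $m$ be its number of edges, and let $y_i$ be its contribution to $y$. Then $\|x_i\|=2^{-j}m/R$, and $y_i$ is $2^{-j}$ times the average slot. The slot in transit accounts for only an $\epsilon$ fraction of this average. Lemma 3.5 therefore bounds both
$$\big|\|y_i\|-\|x_i\|\big|\qquad\text{and}\qquad\sum_v\big(y_i(v)-x_i(v)-B2^{-j}\big)^+$$
by $O(\epsilon\|x_i\|+2^{-j})$. Summing over at most $L$ levels, and using $LB2^{-j}\le\epsilon$, gives (b) and (c). ∎

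**3.3 Proof of Theorem 1.3.** Call an edge *heavy* if $x_e>\epsilon$, and *light* otherwise. Write $x=x^{\rm h}+x^{\rm l}$ accordingly. We first maintain a sparse subgraph $H$ that contains a large matching, and then maintain a matching in $H$.

*The sparse subgraph.* Drop the light values below $\epsilon/n^2$. Truncate the other light values to their leading $\log_2k+1$ bits, and represent each remaining 1-bit by a parallel edge. This gives an $O(\log n)$-level vector with at most $k$ edges per pair of vertices. It is dominated by $x^{\rm l}$ and has total weight at least $(1-\epsilon)\|x^{\rm l}\|-\epsilon$.

Apply Lemma 3.6 three times in succession, and call the result $y$. The numbers of levels after the three applications are
$$L_1=O\big(\log(\tfrac1\epsilon\log n)\big),\qquad L_2=O(\log(L_1/\epsilon)),\qquad L_3=O(\log(L_2/\epsilon)).$$
In particular,
$$2^{L_3}=(\epsilon^{-1}\log\log\log n)^{O(1)}\le\epsilon^{-O(1)}\log\log n. \tag{4}$$

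The multigraph $H$ consists of the edges of $y$, the heavy edges, and one arbitrary edge from the support of $x$ if $x\ne0$. A change to $x$ is processed in worst-case time $\epsilon^{-O(1)}\log\log n$. It causes at most $N=\epsilon^{-O(1)}$ updates to $H$.

*A fractional matching inside $H$.* Each application of Lemma 3.6 starts with at most $k^3$ edges on any pair of vertices. So it raises the weight of that pair by at most $k^3\epsilon^4=\epsilon$. Every pair thus has weight at most $4\epsilon$ in $y$.

Parts (b) and (c) of the lemma, applied three times, give
$$\big|\|y\|-\|x^{\rm l}\|\big|+\sum_v\big(y(v)-x^{\rm l}(v)-3\epsilon\big)^+=O(\epsilon)(\|x\|+1).$$
For the analysis only, merge parallel edges, and lower the weights at each vertex until its excess disappears. This yields a vector $z\le y$ with
$$z_e\le4\epsilon,\qquad z(v)\le x^{\rm l}(v)+3\epsilon,\qquad\|z\|\ge\|x^{\rm l}\|-O(\epsilon)(\|x\|+1). \tag{5}$$

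Consider a vertex set $U$ of odd size. If $|U|\le1/(4\epsilon)$, the weight of $z$ inside $U$ is at most $4\epsilon\binom{|U|}2\le(|U|-1)/2$. Otherwise it is at most $(1+3\epsilon)|U|/2\le(1+O(\epsilon))(|U|-1)/2$. By Edmonds' description of the matching polytope [Edm65], some $z'=z/(1+O(\epsilon))\le z$ is a convex combination of matchings of $H$.

*The matching number of $H$.* Assume $x\ne0$, since otherwise $H$ is empty and there is nothing to prove. Any fractional matching has value at most $3/2$ times the matching number of its support. Hence
$$\mu(H)\ge\max\{1,\ \|z'\|,\ \tfrac23\|x^{\rm h}\|\}=\Omega(\|x\|+1). \tag{6}$$

If $G$ is bipartite, then $(z+x^{\rm h})/(1+3\epsilon)$ is a fractional matching of the bipartite graph $H$. By (5) and (6), $\mu(H)\ge(1-O(\epsilon))\|x\|$.

Suppose instead that $G$ is arbitrary and $x$ is $\epsilon$-approximately maximal. Let $M^*$ be a maximum matching of $G$. For $e=uv\in M^*$, put $\sigma_e=x^{\rm l}(u)+x^{\rm l}(v)$, so that $\sum_{e\in M^*}\sigma_e\le2\|x^{\rm l}\|$.

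Draw a random matching with marginals $z'$. Add to it every heavy edge of $M^*$ whose endpoints are both free. By (5), a heavy edge $e\in M^*$ is added with probability at least $(1-\sigma_e-6\epsilon)^+$. Since $\|x\|\le\frac32\mu(G)$ and $\mu(G)\ge1$, we obtain
$$\mu(H)\ge\sum_{e\in M^*}\Big(\frac{\sigma_e}2+\mathbf 1[e\text{ heavy}]\,(1-\sigma_e)^+\Big)-O(\epsilon)\mu(G).$$
The term of a heavy edge is at least $1/2$, whatever the value of $\sigma_e$. A light edge has an endpoint $v$ with $x^{\rm l}(v)\ge1-\epsilon$, so its term is at least $(1-\epsilon)/2$. Therefore $\mu(H)\ge(1/2-O(\epsilon))\mu(G)$.

*Maintaining a matching in $H$.* It remains to keep a matching of size $(1-O(\epsilon))\mu(H)$. We use the scheme of [GP13]. By (4) and (6),
$$|H|\le2^{L_3}\|y\|+\|x\|/\epsilon+1\le Q\,\mu(H),\qquad\text{where }Q=\epsilon^{-O(1)}\log\log n .$$
A matching within a factor $1-\epsilon$ of maximum can be computed deterministically in $O(|H|\epsilon^{-1}\log\epsilon^{-1})$ time [DP14].

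Divide the changes to $x$ into windows, according to the size of $H$ when each window starts.

- If $|H|<QN/\epsilon$, the window is a single change. After it we recompute the matching from scratch.
- Otherwise the window lasts $\lfloor\epsilon|H|/(QN)\rfloor$ changes. During it we copy $H$ and compute a matching of the copy in the background, as in Lemma 3.5. This matching enters service when the window ends.

Edges deleted from $H$ are removed from the matching in service and from the one being prepared. In both cases the work per change is $QN\epsilon^{-O(1)}$, which is within the claimed bound.

A window of the second kind contains at most $\epsilon|H|/Q\le\epsilon\mu(H)$ updates to $H$. The matching in service is either freshly computed or out of date by at most two such windows. Its size is therefore $(1-O(\epsilon))\mu(H)$, as required. ∎

**3.4 Proof of Theorem 1.5.** Maintain $x$ using Fact 1.4. After each update to $G$, pass the net changes to the algorithm of Theorem 1.3, with all decreases before all increases. The rounding algorithm then sees a fractional matching at every moment. Once the update has been processed, this fractional matching is $\epsilon$-approximately maximal.

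We obtain a $(2+O(\epsilon))$-MCM in amortized time $\epsilon^{-O(1)}\log\log n$, stored as a list. Apply Fact 1.1 to this algorithm, and rescale $\epsilon$. ∎

## 4 What constant update time would require

Our algorithm spends its time on a static coloring problem. Every deterministic algorithm must solve a problem of the same kind.

**Proposition 4.1.** *Suppose that a deterministic algorithm maintains a $\beta$-MCM in amortized time $T\ge1$, and can list it in linear time. Then, in any simple graph with $m$ edges and maximum degree $\Delta$, at least $m/2$ edges can be properly colored with $\lceil\beta(\Delta+1)\rceil$ colors, deterministically and in $O(mT)$ time.*

*Proof.* Insert all the edges. While more than $m/2$ edges remain, list the current matching, give it a new color, and delete its edges. By Vizing's theorem, the remaining graph has a matching of size more than $m/(2(\Delta+1))$. So each color takes more than $m/(2\beta(\Delta+1))$ edges, which gives the bound on the number of colors. There are at most $2m$ updates in total. ∎

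Constant update time would thus give a deterministic linear-time algorithm that properly colors half of the edges with $O(\Delta)$ colors. We know of no such algorithm. The proposition identifies an obstacle, but it is not a lower bound.

## Appendix A. Discussion and Open Problems

The main remaining question is whether a deterministic algorithm can achieve constant update time. Our $\log\log n$ factor comes from Theorem 1.2. The cost of the final matching computation can be pushed down to any fixed iterate of the logarithm, by applying Lemma 3.6 a larger constant number of times.

In Theorem 1.2, each pass fixes only a constant fraction of the remaining bits of the color. The reason is that a vertex must have more edges than there are labels, so that the seeds can be balanced within each label. A faster algorithm would have to avoid this requirement, and also speed up the balancing step.

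Lemma 3.1 is the only place where we operate on a set packed into a word. Replacing it by Lemma 2.1 gives the same theorems with $(\log\ell)^2$ and $(\log\log n)^2$ in place of $\log\ell$ and $\log\log n$.

Finally, we have not optimized the dependence on $\epsilon$. It would be interesting to obtain our dependence on $n$ together with the nearly linear dependence on $1/\epsilon$ that [BKSW24] achieves for bipartite rounding.
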